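\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{{\mathfrak g}}
\newcommand{\G}{\widehat{\g}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\WW}{{\mathbf W}_{q,t}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}

\title[Deformed $\W$--algebras and thin representations]{Deformed $\W$--algebras and thin representations of quantum affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For an arbitrary simple Lie algebra $\g$, the $q$--character of an irreducible representation of $U_q(\G)$ is shown to deform term by term to a field of $\W_{q,t}(\g)$ if and only if the representation is thin. All such fields are given explicitly. We determine the exact range of validity of the Frenkel--Reshetikhin conjecture on fundamental fields, and prove that its extension to all highest weights holds precisely in types $A$ and $B$. We also exhibit an irreducible representation to which no field corresponds, even if derivatives are allowed.
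\end{abstract}

\maketitle

\section{Introduction}

In this paper we study which finite-dimensional representations of the quantum affine algebra $U_q(\G)$ give rise to fields of the deformed $\W$--algebra $\W_{q,t}(\g)$. For $\g$ of classical type, Frenkel and Reshetikhin \cite[Theorem 3]{FR1} constructed a field $T_1(z)$ commuting with the screening operators. It has one term for each basis vector of the vector representation, and as $t\to1$ these terms become the monomials of the $q$--character \cite{FR2}, each with coefficient $1$. We call a field with this property an {\em exact deformation} of the representation. They conjectured that similar fields exist for all fundamental representations, and then for all highest weights. Bouwknegt and Pilch \cite{BP} extended the question to all irreducible representations.

The conjecture on fundamental representations was known in type $A$ \cite{AKOS,FF}, and was proved in rank two in \cite{BP}. The best result so far is due to Assakaf \cite{As}. It covers the types $A_\ell,B_\ell,C_\ell,G_2$, the minuscule nodes in types $D$ and $E$, and the two end nodes of $F_4$. Assakaf also conjectured that a field can be attached to every representation whose $q$--character is multiplicity free and has a single dominant monomial. Representations with multiplicity free $q$--characters are called {\em thin}.

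The same fields appear in gauge theory as $qq$--characters \cite{N,KP1,KP2}, and it was observed there that the fundamental $qq$--character at the trivalent node of $D_4$ contains derivatives. Examples beyond the fundamental ones can be found in \cite{BP,K}, and related tableau sums in type $A$ in \cite{FHSSY}. For fermionic screening operators, a general passage from combinatorial characters to fields was established in \cite{FJM}.

Our main result, Theorem~\ref{main}, states that for every simple $\g$ {\em an irreducible representation has an exact deformation if and only if it is thin}. It also describes all exact deformations. Once the powers of $t$ in the arguments are known, the coefficients are given by a recursion used in \cite{BP,K,As}. The difficulty is that these powers have to satisfy an overdetermined system of linear equations. We show that for a thin representation this system is always solvable.

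Next, we settle the two conjectures of \cite{FR1} (Theorem~\ref{range}). The conjecture on fundamental representations is false at every node outside Assakaf's list. Its extension to all highest weights, with the representations taken to be minimal affinizations, is true in types $A$ and $B$ and false in every other type.

One may hope that allowing derivatives restores the correspondence for all irreducible representations. This is not so. For a certain irreducible representation of $U_q(\widehat{\mathfrak{sl}}_5)$, every field containing a deformation of the highest monomial also contains a term which corresponds to no monomial of the $q$--character (Theorem~\ref{counter}). We do not classify the non-thin representations that can be deformed when derivatives or multiplicities are allowed.

The plan is as follows. In Sect.~2 we translate commutativity with the screening operators into conditions on monomials. In Sect.~3 we describe the $q$--characters of thin representations. Theorem~\ref{main} is proved in Sect.~4, the conjectures of \cite{FR1} are treated in Sect.~5, and the example in type $A_4$ is given in Sect.~6. The Appendix lists some monomials needed in Sect.~5.

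\section{Fields and screening operators}

\subsection{The fields}

Let $\g$ be a simple Lie algebra of rank $\ell$, and let $r_1,\ldots,r_\ell$ be the coprime positive integers proportional to $(\alpha_i,\alpha_i)$. The parameters $q,t$ are generic, coefficients lie in $\C(q,t)$, and $\Lambda=q^{\Z}t^{\Z}$. We use the series $Y_i(z)$, $A_i(z)$, $S_i^\pm(z)$ of \cite[Sect.~3]{FR1}. A {\em field} is a linear combination of normally ordered products of the $Y_i(zy)^{\pm1}$, $y\in\Lambda$, and their derivatives with respect to $\log z$. We omit the signs of normal ordering. The space $\WW(\g)$ consists of the fields commuting with all screening operators $S_i^\pm=\int S_i^\pm(w)\,dw$.

A {\em site} is a pair $\xi=(i,n)$ with $1\le i\le\ell$ and $n\in\Z$. We call $i$ its {\em color} and $n$ its {\em position}. Set $\xi^\pm=(i,n\pm2r_i)$. The sequence $\ldots,\xi^-,\xi,\xi^+,\ldots$ is the {\em line} through $\xi$. Let $N(\xi)$ be the set which contains, for each node $j$ adjacent to $i$, the sites
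$$
(j,n+r_i)\ \text{ if } r_j\ge r_i,\qquad (j,n+1),(j,n+3),\ldots,(j,n+2r_i-1)\ \text{ if } r_j<r_i .
$$
For an integer $d$, called the {\em degree}, put
$$
Y_{\xi,d}=Y_i(zq^{-n}t^d),\qquad A_{\xi,d}=A_i(zq^{-n-r_i}t^{d+1}).
$$
The relation between the $A_i(z)$ and the $Y_j(z)$ then reads
\begin{equation}\label{A}
A_{\xi,d}^{-1}=Y_{\xi,d}^{-1}\,Y_{\xi^+,d+2}^{-1}\prod_{\eta\in N(\xi)}Y_{\eta,d+1}.
\end{equation}
The $A_{\xi,d}$ are multiplicatively independent.

The positions of the sites of $N(\xi)$ lie strictly between those of $\xi$ and $\xi^+$. In particular, the sets $N(\xi)$ with $\xi$ on one line are disjoint. Moreover,
\begin{equation}\label{P}
\bigl(\eta^+\in N(\xi),\ \eta\notin N(\xi)\bigr)\iff\bigl(\xi\in N(\eta),\ \xi^+\notin N(\eta)\bigr).
\end{equation}
Indeed, both sides say that the color $j$ of $\eta$ is adjacent to $i$, and that its position is $n-r_i$, $n-1$ or $n+1-2r_j$, according as $r_j=r_i$, $r_j<r_i$ or $r_j>r_i$.

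Every field is uniquely a sum $F=\sum_M F_M$. Here $M$ runs over the Laurent monomials in the $Y_{\xi,d}$, and $F_M$ is $M$ times a polynomial in the derivatives of positive order of the $\log Y_{\xi,d}$. The monomials with $F_M\ne0$ form the {\em support} of $F$. The field is {\em elementary} if all these polynomials are constants.

We write $u_{\xi,d}(M)$ for the exponent of $Y_{\xi,d}$ in $M$. A monomial is {\em $i$--dominant} if its exponents of color $i$ are nonnegative, and {\em dominant} if this holds for all $i$. Variables of color $i$ have weight $\omega_i$. Setting $t=1$ amounts to forgetting degrees: $Y_{\xi,d}\mapsto Y_\xi$, $A_{\xi,d}\mapsto A_\xi$. We denote the image of $M$ by $\ol M$, and call $M$ a {\em lift} of $\ol M$. The exponent of $Y_\xi$ in a monomial $m$ is denoted by $u_\xi(m)$.

\subsection{Commutation with the screening operators}

Fix $i$. To treat both screening currents at once, put
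$$
(a,b)=(q^{-r_i},t)\ \text{ for } S=S_i^-,\qquad (a,b)=(t,q^{-r_i})\ \text{ for } S=S_i^+,
$$
and set $p=p_i=ab$,
$$
\phi(w,y)=\frac{w-y/a}{w-ay},\qquad s_i(x)=\frac{(1-a^2x)(1-b^2x)}{(1-x)(1-p^2x)} .
$$
The function $s_i$ is the same in the two cases. By \cite[Sect.~3.2]{FR1} (see also \cite[Sect.~3]{BP}), the products $Y_i(y)S(w)$ and $S(w)Y_i(y)$ are the two expansions of $\phi(w,y)$ times the normally ordered product. The $Y_j$ with $j\ne i$ have trivial contraction with $S$, and
\begin{equation}\label{diff}
S(wb^2)=p^{-2}A_i(wb)S(w).
\end{equation}

By homogeneity we may put $z=1$. Let $F^w$ be the result of substituting the function $\phi(w,y)Y_i(y)$ for $Y_i(y)$ in a field $F$. Up to sign, the commutator of $F$ with $\int S(w)dw$ is the sum of the residues of $F^wS(w)dw$ at $w\in\C^\times$. Direct computation using \eqref{diff} gives
\begin{gather}
\Res_{w=ay}\phi(w,y)S(w)dw+A_i(py)^{-1}\Res_{w=ab^2y}\frac{S(w)dw}{\phi(w,p^2y)}=0,\label{basic}\\
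\frac{\phi(ay,y')}{\phi(ab^2y,y')}=s_i(y/y'),\qquad s_i(x)=s_i(p^{-2}x^{-1}).\label{ratio}
\end{gather}
The following lemma goes back to \cite[Sect.~3]{BP}.

\begin{lem}\label{block}
Suppose that $y_k/y_l\notin\{1,p^{\pm2}\}$ for $k\ne l$, and let $G$ be a monomial in the $Y_j$, $j\ne i$. Then the expression
\begin{equation}\label{E}
G\prod_{l=1}^nY_i(zy_l)\sum_{J\subset\{1,\ldots,n\}}\ \prod_{k\in J,\,l\notin J}s_i(y_k/y_l)\prod_{k\in J}A_i(zpy_k)^{-1}
\end{equation}
commutes with $S_i^+$ and $S_i^-$.
\end{lem}

\begin{proof}
By continuity we may take the $y_k$ generic, so that all poles in $w$ are simple. For $k\notin J$, the ratio of the coefficients of the terms $J\cup\{k\}$ and $J$ is
\begin{equation}\label{Erec}
\prod_{l\notin J,\,l\ne k}s_i(y_k/y_l)\prod_{l\in J}s_i\bigl(y_k/(p^2y_l)\bigr)^{-1}.
\end{equation}
By \eqref{basic} and \eqref{ratio}, the residue of the term $J$ at $ay_k$ cancels the residue of the term $J\cup\{k\}$ at $ab^2y_k$. This accounts for all poles.
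\end{proof}

We also need necessary conditions. For a monomial $M$ and $y\in\Lambda$, let $u_y$ be the exponent of $Y_i(zy)$ in $M$. Define monomials $M^{[k]}$, $k\in\Z$, by
$$
M^{[0]}=M,\qquad M^{[k+1]}=M^{[k]}A_i(zpyb^{2k})^{-1}.
$$

\begin{lem}\label{forced}
Let $F$ commute with $\int S(w)dw$, and let $M$ lie in its support.

{\rm (a)} If $u_y>u_{ya^2}$, then the support contains $M^{[k]}$ for some $k\ne0$.

{\rm (b)} Suppose that $F$ is elementary, that $u_y>0$ and $u_{ya^2}=u_{yb^2}=u_{yp^2}=0$, and that the support contains no $M^{[k]}$ with $k\ne0,1$. Then $u_y=1$, and the ratio of the coefficients of $M^{[1]}$ and $M$ equals $\prod_{y'\ne y}s_i(y/y')^{u_{y'}}$.
\end{lem}

\begin{proof}
Consider the derivatives of all orders $\ge0$ of the $\log Y_j$ at the points of $\Lambda$, and of $\log S$ at one point $w$ of each coset of $b^{2\Z}$. As linear forms in the nonzero modes $y_j[n]$ of the Heisenberg algebra, they are linearly independent. Indeed, the coefficient of $y_i[n]$ in a linear relation gives
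$$
(p^n+p^{-n})\sum_wP_w(n)w^{-n}=(b^n-b^{-n})\sum_yQ_y(n)y^{-n},\qquad n\ne0,
$$
with polynomials $P_w,Q_y$. This is an identity in the group ring of $\Lambda$ over $\C[n]$. Modulo $b^2-1$ the element $p+p^{-1}$ is not a zero divisor, so all $P_w$ vanish. The remaining coefficients of the relation then vanish too.

It follows that the commutator is zero only if it is formally zero modulo \eqref{diff}. Collecting its terms containing the monomial $MS(ay)$, we obtain
\begin{equation}\label{chain}
\sum_{k\in\Z}\Res_{w=ayb^{2k}}\ (F_{M^{[k]}})^w\,S(w)\,dw=0 .
\end{equation}
The part of $(F_M)^w$ of highest degree in the logarithmic derivatives is the corresponding part of $F_M$ multiplied by $\prod_{y'}\phi(w,y')^{u_{y'}}$. It has a pole of order $u_y-u_{ya^2}$ at $ay$. Since the Taylor coefficients of $S$ at $ay$ are independent variables, the term $k=0$ of \eqref{chain} is nonzero. This proves (a).

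In case (b), the term $k=1$ has a simple pole, so its residue involves no derivatives of $S$. Hence the pole of the term $k=0$ is simple as well, that is, $u_y=1$. The ratio is found from \eqref{basic} and \eqref{ratio}.
\end{proof}

Let us restate part (a) for $y=q^{-n}t^d$ and $\xi=(i,n)$.
\begin{itemize}
\item For $S_i^-$, the hypothesis is $u_{\xi,d}>u_{\xi^+,d}$, and $M^{[k+1]}=M^{[k]}A_{\xi,d+2k}^{-1}$. Thus $M^{[k]}$ is a lift of $\ol MA_\xi^{-k}$.
\item For $S_i^+$, the hypothesis is $u_{\xi,d}>u_{\xi,d+2}$, and $M^{[k+1]}=M^{[k]}A_{(i,n+2kr_i),d}^{-1}$.
\end{itemize}

\subsection{Minimal monomials}

If $M'=M\prod A_{\xi,d}^{-v_{\xi,d}}$ with $v_{\xi,d}\in\Z$, put $v_d=\sum_\xi v_{\xi,d}$. We write $M'\prec M$ if the nonzero $v_d$ with the smallest $d$ exists and is negative. The {\em $i$--class} of $M$ consists of the monomials of the support which differ from $M$ by a product of factors $A_{\xi,d}^{\pm1}$ of color $i$.

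\begin{lem}\label{minimal}
Let $F$ commute with $S_i^-$. A monomial $M$ of its support which is minimal for $\prec$ in its $i$--class is $i$--dominant.
\end{lem}

\begin{proof}
Fix $d$. Let $M'$ be a member of the class with $v_{d'}=0$ for all $d'<d$, for instance $M$ itself. Suppose that $M'$ involves a variable of color $i$ and degree $d$. Then $u_{\xi,d}(M')>u_{\xi^+,d}(M')$ for some $\xi$ of color $i$, since only finitely many exponents are nonzero. Apply Lemma~\ref{forced}(a) at any such $\xi$. Negative $k$ are excluded by the minimality of $M$, so the class contains
\begin{equation}\label{step}
M'A_{\xi,d}^{-1}A_{\xi,d+2}^{-1}\cdots A_{\xi,d+2k-2}^{-1}
\end{equation}
for some $k\ge1$. Among the exponents of color $i$ and degree $d$, this step lowers $u_{\xi,d}$ by one and changes no other. Repeating it, we must arrive at a monomial in which all these exponents vanish, because the support is finite. Hence they were nonnegative in $M$.
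\end{proof}

\section{Thin representations}

\subsection{Recollections on $q$--characters}

We identify $Y_{(i,n)}$ with the variable $Y_{i,q^n}$ of \cite{FR2,FM}. From now on $V$ is an irreducible finite-dimensional representation of $U_q(\G)$ whose highest monomial $m_+$ is a product of these variables. We also write $V=L(m_+)$. Let $V=\bigoplus V_m$ be its decomposition into generalized eigenspaces of the loop Cartan subalgebra, so that $\chi_q(V)=\sum(\dim V_m)\,m$. Let $\MM$ be the set of monomials that occur. We use three standard facts.

\smallskip
(Q1) Each $m\in\MM$ is uniquely of the form $m_+\prod A_\xi^{-v_\xi(m)}$ with $v_\xi(m)\ge0$, and $\dim V_{m_+}=1$ \cite{FM}. We call $\sum v_\xi(m)$ the {\em height} of $m$.

\smallskip
(Q2) The Drinfeld generators $x^\pm_{i,n}$ map $V_m$ into the sum of the spaces $V_{mA_\xi^{\pm1}}$ with $\xi$ of color $i$ \cite{MY2}.

\smallskip
(Q3) Let $U_i$ be generated by the $x^\pm_{i,n}$ and the loop Cartan subalgebra. A {\em string} is a set of consecutive sites $\xi_1,\ldots,\xi_k$ on a line. The factors of color $i$ of an $i$--dominant monomial $m$ split uniquely into strings, any two of which are either nested or have a union which is not a string. Put
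$$
L_i(m)=m\prod_{\text{strings}}\bigl(1+A_{\xi_k}^{-1}+A_{\xi_k}^{-1}A_{\xi_{k-1}}^{-1}+\cdots+A_{\xi_k}^{-1}\cdots A_{\xi_1}^{-1}\bigr).
$$
Every composition factor of $V$ over $U_i$ has a character of this form. The terms of $\chi_q(V)$ which differ from $m_+$ only by factors $A_\xi^{-1}$ of color $i$ add up to $L_i(m_+)$. See \cite{CP,FM,H}.

\begin{lem}\label{top}
Suppose that $m_+$ is square-free. Let $T\in\WW(\g)$ be a field whose support consists of lifts of elements of $\MM$ and contains a lift of $m_+$. Then the support contains a dominant lift of $m_+$.
\end{lem}

\begin{proof}
Among the lifts of $m_+$ in the support choose $M$ minimal for $\prec$. Let $M'$ be minimal in the $i$--class of $M$. By Lemma~\ref{minimal} and (Q3), $\ol{M'}$ is an $i$--dominant monomial of $L_i(m_+)$. As $m_+$ is square-free, $\ol{M'}=m_+$. Therefore $M$ is itself minimal in its $i$--class, and so it is $i$--dominant.
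\end{proof}

\subsection{Moves}

We say that the {\em move} at $\xi$ is allowed in $m$ if $(u_\xi,u_{\xi^+})=(1,0)$. It takes $m$ to $mA_\xi^{-1}$. The {\em inverse move} at $\xi$ is allowed if $(u_\xi,u_{\xi^+})=(0,-1)$, and takes $m$ to $mA_\xi$. Consider the following conditions.

\smallskip
(M1) In every $m\in\MM$ all exponents are $0$ or $\pm1$, and $(u_\xi,u_{\xi^+})\ne(1,-1)$ for all $\xi$.

(M2) The set $\MM$ is closed under allowed moves and inverse moves.

\smallskip
Let $\OO$ be the set of monomials obtained from $m_+$ by sequences of allowed moves. The proof of part (c) below is the usual argument for chip-firing games \cite{BLS}.

\begin{lem}\label{lattice}
Assume {\rm (M1)} and {\rm (M2)}.

{\rm (a)} If the moves at $\xi\ne\eta$ are both allowed in some $m\in\MM$, then $A_\xi$ involves neither $Y_\eta$ nor $Y_{\eta^+}$. The same holds for inverse moves.

{\rm (b)} The set $\OO$ is closed under inverse moves.

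{\rm (c)} For $m,m'\in\OO$, the monomials $m\vee m'$ and $m\wedge m'$ defined by the componentwise maximum and minimum of $v(m)$ and $v(m')$ lie in $\OO$. The monomial $m\vee m'$ is obtained from $m$ by allowed moves.
\end{lem}

\begin{proof}
(a) For equal colors this is clear, so let the colors differ. For moves, $\eta\in N(\xi)$ or $\xi\in N(\eta)$ would produce an exponent $2$. Then \eqref{P} excludes $\eta^+\in N(\xi)$. For inverse moves, $\eta^+\in N(\xi)$ or $\xi^+\in N(\eta)$ would produce an exponent $-2$. Then \eqref{P}, with $\xi$ and $\eta$ interchanged, excludes $\eta\in N(\xi)$.

(b) We use induction on the height. Let $m$ be obtained from $m'\in\OO$ by the move at $\xi$, and let the inverse move at $\eta\ne\xi$ be allowed in $m$. By (a) it is allowed in $m'$, so $m'A_\eta\in\OO$. Again by (a), the move at $\xi$ is allowed in $m'A_\eta$, and it gives $mA_\eta$.

(c) Consider two sequences of moves starting at the same monomial. We claim that the first can be prolonged so that each site occurs the maximum of the two numbers of times. Let $\xi$ be the initial move of the second sequence. By (a), it stays allowed along the first sequence until it is made. Append it if it does not occur, and commute it to the front. The claim now follows by induction on the length of the second sequence. This gives the statements on $m\vee m'$. The same claim holds for inverse moves. Applying it at $m\vee m'$ and using (b), we get $m\wedge m'\in\OO$.
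\end{proof}

The last step in the next proof is a variant of the criterion of Mukhin and Young \cite{MY1}.

\begin{prop}\label{thin}
The representation $V$ is thin if and only if $u_\xi(m)-u_{\xi^+}(m)\le1$ for all $m\in\MM$ and all $\xi$. In this case {\rm (M1)} and {\rm (M2)} hold, and $\MM=\OO$.
\end{prop}

\begin{proof}
Suppose first that some $L_i(m)$ occurring in (Q3) has $u_\xi(m)\ge2$ with $\xi$ of color $i$. Then two of its strings are nested. The factor $A_\eta^{-1}$, where $\eta$ is the last site of the smaller one, can be taken from either string, so $V$ is not thin. Also, the term of $L_i(m)$ which uses exactly the sites with position greater than that of $\xi$ has $u_\xi\ge2$ and $u_{\xi^+}=0$. So both conditions fail.

Otherwise the strings of each $L_i(m)$ are separated by gaps. In every term, the exponents along $\xi_1,\ldots,\xi_k,\xi_k^+$ are $1,\ldots,1,0,-1,\ldots,-1$. This gives (M1) and the inequality. It also shows that the terms of $L_i(m)$ form one class under the moves and inverse moves of color $i$, and that two terms differing by one factor $A_\xi$ are related by an allowed move. Hence (M2) holds and $\dim V_m$ is constant along moves, so $\dim V_m=1$ on $\OO$.

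It remains to prove that $\MM=\OO$. Let $m^*\in\MM\setminus\OO$ have minimal height. No nonzero vector of $V_{m^*}$ is killed by all $x^+_{i,n}$. By (Q2), there is a site $\xi$, of color $i$ say, with $m=m^*A_\xi\in\OO$. This site is unique, since otherwise $m^*\in\OO$ by Lemma~\ref{lattice}(c). Thus every nonzero vector of $V_{m^*}$ generates the line $V_m$ under $U_i$. On the other hand $V_{m^*}\subset U_iV_m$, because $V$ is generated from $V_{m_+}$ by the $x^-_{j,n}$. So a simple quotient of $U_iV_m$ contains both $m$ and $m^*$. Then the move at $\xi$ is allowed in $m$, a contradiction.
\end{proof}

In particular, a thin irreducible representation has only one dominant monomial.

\section{Fields associated to thin representations}

\subsection{Statement of the theorem}

An {\em exact deformation} of $V$ is a field $\sum_{k=1}^{\dim V}c_kM_k$ in $\WW(\g)$ such that the monomials $M_k$ are distinct, $c_k(q,1)=1$ for all $k$, and $\sum_k\ol{M_k}=\chi_q(V)$.

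Let $V$ be thin, and let $\zeta$ be a site occurring in $m_+$. Put
$$
\MM_\zeta=\{m\in\MM:\ v_\zeta(m)=0,\ u_{\zeta^-}(m)=1\}.
$$
We call $\zeta$ {\em free} if $\MM_\zeta$ is empty, and {\em bound} otherwise.

A {\em grading} of $V$ assigns an integer $d_m(\xi)$ to each $m\in\MM$ and each site with $u_\xi(m)\ne0$. It defines lifts $\wt m=\prod_\xi Y_{\xi,d_m(\xi)}^{u_\xi(m)}$, and we require:

\smallskip
(G1) if the move at $\xi$ takes $m$ to $m'$, then $\wt{m'}=\wt m\,A_{\xi,d_m(\xi)}^{-1}$;

(G2) if $u_\xi(m)=u_{\xi^+}(m)\ne0$, then $d_m(\xi)=d_m(\xi^+)$.

\smallskip
For $\xi=(i,n)$ put $y_m(\xi)=q^{-n}t^{d_m(\xi)}$. To a move at $\xi$ allowed in $m$ we attach the factor
\begin{equation}\label{gamma}
\gamma(m,\xi)=\prod_{\eta\ne\xi\text{ of color }i}s_i\left(\frac{y_m(\xi)}{y_m(\eta)}\right)^{u_\eta(m)} .
\end{equation}

\begin{thm}\label{main}
Let $\g$ be a simple Lie algebra. An irreducible representation $V$ has an exact deformation if and only if it is thin.

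If $V$ is thin, every choice of integers $d_{m_+}(\zeta)$ at the free sites extends to a unique grading. The exact deformations of $V$ are precisely the fields
\begin{equation}\label{TV}
T_V(z)=\sum_{m\in\MM}c(m)\,\wt m
\end{equation}
attached to these gradings, where $c(m)$ is the product of the factors \eqref{gamma} along any sequence of moves from $m_+$ to $m$.
\end{thm}

The proof occupies Sects.~4.2--4.5. In Sects.~4.2--4.4 the representation $V$ is thin.

\subsection{Construction of the grading}

Let $\zeta$ be bound and $m,m'\in\MM_\zeta$. The exponents of $Y_{\zeta^-}$ in $m\vee m'$ and $m\wedge m'$ add up to $2$, so both equal $1$. Hence $\MM_\zeta$ is closed under $\wedge$, and it has an element $m_\zeta$ with the least vector $v$. By Lemma~\ref{lattice}(c), every $m\in\MM_\zeta$ is obtained from $m_\zeta$ by moves other than $\zeta$. These moves involve neither $Y_\zeta$ nor $Y_{\zeta^-}$. Indeed, an exponent equal to $1$ can only be changed by the move at its own site, and the move at $\zeta^-$ is not allowed while $u_\zeta=1$.

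Fix a sequence of moves from $m_+$ to $m_\zeta$. Each factor with exponent $1$ met along it either comes from $m_+$, or was created by a move at a site of smaller position. Tracing $Y_{\zeta^-}$ back in this way, we reach after $k\ge0$ steps a site $\zeta'$ of $m_+$, whose position is smaller than that of $\zeta$. Given (G1), condition (G2) for the sites $\zeta^-,\zeta$ of $m_\zeta$ says that
\begin{equation}\label{parent}
d_{m_+}(\zeta)=d_{m_+}(\zeta')+k .
\end{equation}
By induction on the position, these equations determine the degrees at the bound sites from arbitrary degrees at the free ones. Together with (G1) this proves uniqueness.

We now show that \eqref{parent} implies all the other conditions. We will use the following operation. Let $u_\eta(m)=-1$, and go backwards along the line from $\eta$ to the first site $\sigma$ with $u_\sigma\ne-1$. By (M1), $u_\sigma=0$. The inverse moves at $\sigma,\sigma^+,\ldots,\eta^-$ can then be made in succession, and they leave exponent $1$ at these sites. We call this {\em unwinding} $\eta$.

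Suppose that the degrees have been defined up to height $H$, and that they satisfy (G1) and (G2) there. For $H=0$ this holds by \eqref{parent}. We pass to height $H+1$ in three steps.

\medskip
\noindent{\em Step 1. Let the move at $\xi$ be allowed in a monomial $m$ of height $H$, and let $\eta\in N(\xi)$ have $u_\eta(m)=-1$. Then $d_m(\eta)=d_m(\xi)+1$.}

Let $\sigma$ be the site at which the unwinding of $\eta$ starts. Suppose that $\sigma\in N(\xi)$. Then $\sigma^+\in N(\xi)$ as well, so the color of $\xi$ is long and that of $\sigma$ is short. The positions in $N(\sigma)$ lie strictly between those of $\xi$ and $\xi^+$. Hence the moves at $\xi$ and $\sigma$ are both allowed in $mA_\sigma$, contrary to Lemma~\ref{lattice}(a).

Thus $\sigma\notin N(\xi)$, and one of the sites $\sigma,\ldots,\eta^-$, say $\tau$, satisfies $\tau^+\in N(\xi)$ and $\tau\notin N(\xi)$. By (G2), $d_m(\eta)=d_m(\tau^+)$. By \eqref{P}, $\xi\in N(\tau)$. In the unwinding, the inverse moves preceding $\tau$ involve neither $Y_\xi$ nor $Y_{\tau^+}$, and the inverse move at $\tau$ removes both $Y_\xi$ and $Y_{\tau^+}^{-1}$. By (G1) and \eqref{A}, $d_m(\tau^+)=d_m(\xi)+1$.

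\medskip
\noindent{\em Step 2. Definition of the degrees at height $H+1$.}

By Step 1, all cancellations in $mA_\xi^{-1}$ also take place in $\wt mA_{\xi,d_m(\xi)}^{-1}$. So this product defines degrees for $m'=mA_\xi^{-1}$. Suppose that $m'$ is also obtained by a move at $\eta\ne\xi$. By Lemma~\ref{lattice}(a), both moves are allowed in $m_0=m'A_\xi A_\eta$, and both definitions give
$$
\wt{m'}=\wt{m_0}\,A_{\xi,d_{m_0}(\xi)}^{-1}A_{\eta,d_{m_0}(\eta)}^{-1}.
$$
Hence the degrees are well defined, and (G1) holds up to height $H+1$.

\medskip
\noindent{\em Step 3. Condition {\rm (G2)} for a monomial $m$ of height $H+1$.}

If $u_\xi=u_{\xi^+}=-1$, unwind $\xi^+$. The resulting factors at $\xi^-$ and $\xi$ have the same degree $d$ by induction, so $d_m(\xi)=d_m(\xi^+)=d+2$.

Now let $u_\xi=u_{\xi^+}=1$. Among the sites with $v_\eta(m)>0$ choose $\eta$ so that the position of $\eta^+$ is maximal. Then $u_{\eta^+}(m)=-1$. Indeed, this is so after the move at $\eta$, and a later move raising this exponent would contradict maximality.

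Suppose that the position of $\eta^+$ does not exceed that of $\xi^+$. Then no move has created $Y_{\xi^+}$, and $v_{\xi^+}(m)=0$. So $\zeta=\xi^+$ is a site of $m_+$, and $m\in\MM_\zeta$. The required equality holds in $m_\zeta$ by \eqref{parent}, and it persists along the moves from $m_\zeta$ to $m$.

Suppose that the position of $\eta^+$ exceeds that of $\xi^+$. Let the unwinding of $\eta^+$ consist of the inverse moves at $\sigma,\sigma^+,\ldots,\eta$. There are four cases.
\begin{enumerate}
\item Neither $\xi$ nor $\xi^+$ lies in $N(\sigma)$. Then the equality is inherited from $mA_\sigma$.
\item Both lie in $N(\sigma)$. Then the two factors are created by one move, so they have the same degree.
\item Only $\xi^+$ lies in $N(\sigma)$. Then the moves at $\xi$ and $\sigma$ are both allowed in $mA_\sigma$, contrary to Lemma~\ref{lattice}(a).
\item Only $\xi$ lies in $N(\sigma)$. By \eqref{P}, $\sigma^+\in N(\xi)$. Let $\tau$ be the last site of $N(\xi)$ on the line through $\sigma$. By \eqref{P} again, $\xi^+\in N(\tau)$. The position of $\tau$ is less than that of $\xi^+$, so $\tau$ is one of $\sigma^+,\ldots,\eta$. After the inverse moves at $\sigma,\ldots,\tau$, the factors at these sites have a common degree $d$ by induction. The factors $Y_\xi$ and $Y_{\xi^+}$ of $m$ are created from them by the moves at $\sigma$ and $\tau$, so both have degree $d+1$.
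\end{enumerate}
This completes the construction of the grading.

\subsection{The coefficients}

We first check that $c(m)$ does not depend on the sequence of moves. As in Step 2, it suffices to compare the two orders of two moves allowed in the same monomial $m$. Let them be at $\xi$ and $\eta$, of colors $i$ and $j$, and put $y=y_m(\xi)$, $y'=y_m(\eta)$. We must show that
$$
R=\gamma(mA_\eta^{-1},\xi)/\gamma(m,\xi)
$$
is symmetric in $\xi$ and $\eta$. If $i=j$, then $R=s_i(y/y')^{-1}s_i(y'/y)^{-1}$ by \eqref{ratio}. If $i,j$ are distinct and not adjacent, then $R=1$. If they are adjacent, write
$$
s_i(x)=\frac{f(q^{-r_i}p_ix)}{f(q^{r_i}p_ix)},\qquad f(x)=\frac{1-x/t}{1-xt}.
$$
The product over the sites of color $i$ in $N(\eta)$ telescopes to
$$
R=\frac{f(q^{-r}x)}{f(q^rx)},\qquad x=\frac{p_iy}{p_jy'},\quad r=\max(r_i,r_j).
$$
This is invariant under $x\mapsto x^{-1}$, because $f(x)f(x^{-1})=t^{-2}$.

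In \eqref{gamma} only sites $\eta\ne\xi,\xi^+$ contribute. For them the function $s_i$ is regular at $t=1$, with value $1$. Hence $c(m)=1$ at $t=1$.

Now fix $i$, and split $\chi_q(V)$ into the sums $L_i(m)$ of (Q3). For such an $m$ write $\wt m=G\prod_lY_i(zy_l)$, where $G$ does not involve $Y_i$. The $y_l$ belong to distinct sites. By (G2), consecutive sites of a string satisfy $y_l=q^{-2r_i}y_k$, so that $s_i(y_k/y_l)=0$, and no ratio $y_l/y_k$ equals $p_i^2$. Therefore Lemma~\ref{block} applies, and in \eqref{E} only the sets $J$ meeting every string in a final segment survive. By (G1), the surviving monomials are the lifts of the terms of $L_i(m)$. The ratio \eqref{Erec} coincides with \eqref{gamma}. So the part of \eqref{TV} corresponding to $L_i(m)$ is $c(m)$ times \eqref{E}, and it commutes with $S_i^\pm$. Thus $T_V(z)$ is an exact deformation.

\subsection{There are no other exact deformations}

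Let $T$ be an exact deformation. Its support contains one lift $\wt m$ of each $m\in\MM$. By Lemma~\ref{top}, the lift of $m_+$ has the form $\prod Y_{\zeta,d_{m_+}(\zeta)}$. Suppose that up to height $H$ the lifts are given by degrees $d_m(\xi)$ satisfying (G1).

Let $m$ have height at most $H$, and let $u_\xi(m)=1$. Assume that $u_{\xi^+}(m)=0$, or that $u_{\xi^+}(m)=1$ and $d_m(\xi^+)\ne d_m(\xi)$. By Lemma~\ref{forced}(a) for $S_i^-$, the support contains $\wt m^{[k]}$ for some $k\ne0$, and then $mA_\xi^{-k}\in\MM$. By (M1), $k>0$. By Lemma~\ref{lattice}(c), the move at $\xi$ is allowed, so $u_{\xi^+}(m)=0$. By (M1) again, $k=1$.

This proves (G2) for positive exponents, and (G2) for negative exponents follows by unwinding. It also shows that the lift of $mA_\xi^{-1}$ is $\wt mA_{\xi,d_m(\xi)}^{-1}$ for every allowed move. By Step 1, the lifts at height $H+1$ are therefore again given by degrees satisfying (G1). So the support of $T$ comes from a grading. By Lemma~\ref{forced}(b), the ratio of the coefficients along a move is \eqref{gamma}. Hence $T$ is the field \eqref{TV}, up to the overall factor given by its highest coefficient. In Theorem~\ref{main}, fields differing by such a factor are identified.

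\subsection{Representations which are not thin}

Suppose that $V$ is not thin and has an exact deformation $T$. By Proposition~\ref{thin} there is a site $\xi$, of color $i$ say, such that the maximum $U$ of the function
$$
\kappa(M)=u_\xi(\ol M)-u_{\xi^+}(\ol M)
$$
on the support of $T$ is at least $2$. Let $\Phi$ be the part of the support where $\kappa=U$. Multiplication by $A_{\xi^-,d}$ or by $A_{\xi^+,d}^{-1}$ raises $\kappa$ by one. The factors $A^{\pm1}$ at the other sites of color $i$ do not change $\kappa$.

Apply Lemma~\ref{forced} for $S_i^+$ to a monomial $M\in\Phi$. At the site $\xi$, only $M^{[0]}$ and $M^{[1]}$ can lie in the support. At the site $\xi^+$, only $M^{[0]}$ and $M^{[-1]}$ can. If $M$ involves some $Y_{\xi,d}$, then $u_{\xi,d}>u_{\xi,d+2}$ for some $d$, and hence $MA_{\xi,d}^{-1}\in\Phi$. In the same way, if $M$ involves some $Y_{\xi^+,d}$, then $MA_{\xi,d}\in\Phi$ for some $d$.

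Choose $M\in\Phi$ with $\ol M$ of minimal height. It involves no $Y_{\xi^+,d}$. Multiplying it successively by suitable factors $A_{\xi,d}^{-1}$, we reach a monomial involving no $Y_{\xi,d}$. So all exponents $u_{\xi,d}(M)$ are nonnegative, and their sum is $U$.

Let $e$ be the largest degree with $u_{\xi,e}(M)>0$. Lemma~\ref{forced}(b) shows that $u_{\xi,e}(M)=1$, and that the ratio of the coefficients of $MA_{\xi,e}^{-1}$ and $M$ tends to
$$
\prod_{d<e}\left(\frac{e-d+2}{e-d}\right)^{u_{\xi,d}(M)}
$$
as $t\to1$. Since $U\ge2$, this number is greater than $1$, whereas both coefficients tend to $1$. This contradiction completes the proof of Theorem~\ref{main}.\qed

\begin{rem}
For the vector representations, \eqref{TV} is the field $T_1(z)$ of \cite{FR1}. Its one nontrivial coefficient in type $B_\ell$ is $s_\ell(q^{-2})$. For the evaluation representation of type $A_\ell$ with highest weight $\omega_{i_1}+\cdots+\omega_{i_n}$, where $i_1\le\cdots\le i_n$, the highest term is $\prod_kY_{i_k}(zq^{-i_k-2k}t^{i_k})$, up to a shift of $z$.

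Theorem~\ref{main} supplies the fields predicted in \cite[Conjecture B]{As}, provided that the powers of $t$ in the highest monomial are chosen according to \eqref{parent}.\qed
\end{rem}

\section{The conjectures of Frenkel and Reshetikhin}

\subsection{Statements}

Call a field {\em positive} if it is elementary and each of its nonzero coefficients becomes a positive integer at $t=1$. Such fields can deform representations which are not thin. For example, for $\g=A_1$ formula \eqref{E} with $(y_1,y_2)=(1,t^2)$ has three terms, whose coefficients tend to $1,2,1$.

For a dominant weight $\lambda$, let $V_\lambda$ be a minimal affinization with highest weight $\lambda$. For $\lambda=k\omega_i$ this is the Kirillov--Reshetikhin module, whose highest monomial is a single string. The following statements are Conjecture~1 of \cite{FR1} and its extension proposed in \cite[Sect.~6.1]{FR1}. The choice of $V_\lambda$ is not specified there.

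\begin{conj}\label{c1}
There is a positive field in $\WW(\g)$, equal to $Y_i(z)$ plus a combination of monomials $Y_i(z)\prod A_{\xi,d}^{-1}$, whose weights, counted with the coefficients at $t=1$, are the weights of $V_{\omega_i}$.
\end{conj}

\begin{conj}\label{c2}
For every dominant weight $\lambda$ there is a positive field in $\WW(\g)$ which becomes $\chi_q(V_\lambda)$ at $t=1$.
\end{conj}

\begin{thm}\label{range}
{\rm (a)} Conjecture~\ref{c1} holds for $(\g,i)$ if and only if $\g$ is of type $A_\ell$, $B_\ell$, $C_\ell$ or $G_2$, or $\omega_i$ is minuscule, or $\g=F_4$ and $i$ is an end node.

{\rm (b)} Conjecture~\ref{c2} holds if and only if $\g$ is isomorphic to a Lie algebra of type $A_\ell$ or $B_\ell$.
\end{thm}

The ``if'' part of (a) is \cite[Theorem B]{As}. The ``if'' part of (b) follows from Theorem~\ref{main}, because minimal affinizations in types $A$ and $B$ are thin \cite{MY1}. For the converse statements we study the terms of extremal weight.

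\subsection{Extremal monomials}

Let $M_0$ be a product of $k$ variables of color $i$ and degree $0$. Let $h$ be the Coxeter number, and put
\begin{equation}\label{knit}
M_{d+1}=M_d\prod_\xi A_{\xi,d}^{-u_{\xi,d}(M_d)},\qquad 0\le d<h .
\end{equation}
This is an instance of the braid group action of \cite{BP}.

Let $I_d$ be the set of nodes whose distance from $i$ has the parity of $d$. By induction, the variables in $M_d$ have degree $d$ if their color is in $I_d$, and degree $d+1$ otherwise. On weights, \eqref{knit} acts as the product of the commuting simple reflections indexed by $I_d$. The product of these $h$ elements is a reduced expression of the longest element of the Weyl group \cite[Ch.~V, \S6, Exercise 2]{Bo}. Therefore, for $0\le d<h$ and $j\in I_d$, the total exponents of color $j$ in $M_d$ are the numbers $k\langle\omega_i,\beta^\vee\rangle$, where $\beta$ runs over all positive roots.

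\begin{prop}\label{extremal}
Let $T\in\WW(\g)$. Suppose that all weights in its support are weights of $V_{k\omega_i}$, that each Weyl conjugate of $k\omega_i$ is the weight of exactly one monomial of the support, and that the support contains $M_0$. If $u_{\xi,d}(M_d)\ge2$ for some $\xi$ and some $d<h$, then $T$ is not elementary.
\end{prop}

\begin{proof}
Perform \eqref{knit} one color at a time. Suppose that the current monomial $M$ lies in the support, and let $j\in I_d$ be the next color. Let $\nu$ be the weight of $M$, and put $n=\langle\nu,\alpha_j^\vee\rangle\ge0$. As $\nu$ is extremal, the weights in the $j$--class of $M$ lie between $\nu-n\alpha_j$ and $\nu$.

Let $M'$ be minimal in this class. It is $j$--dominant by Lemma~\ref{minimal}. For each $y$, the alternating sum $\sum_l(-1)^lu_{yp_j^{2l}}$ of exponents of color $j$ is constant on the class. Summing over all $y$ of degree $d$, we find that the total exponent of color $j$ in $M'$ is at least $n$. So $M'$ has weight $\nu$, and $M'=M$.

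Now apply to $M$ the procedure in the proof of Lemma~\ref{minimal}, always choosing a site of the largest position with $u_{\xi,d}>0$. It takes $n$ steps. A step \eqref{step} with more than one factor would lead to a weight below $\nu-n\alpha_j$. Hence at every stage only the one-factor step leads to a monomial of the support. So the next monomial in \eqref{knit} lies in the support, and the induction continues.

At the moment when a site $\xi$ is first chosen, the current monomial has
$$
u_{\xi,d}=u_{\xi,d}(M_d),\qquad u_{\xi^+,d}=u_{\xi,d+2}=u_{\xi^+,d+2}=0 .
$$
If $T$ is elementary, Lemma~\ref{forced}(b) for $S_j^-$ gives $u_{\xi,d}(M_d)=1$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{range}]
A field as in Conjecture~\ref{c1} satisfies the hypotheses of Proposition~\ref{extremal} with $M_0=Y_i(z)$. If $\g$ is simply-laced, the position of every variable in $M_d$ equals its degree. Hence all numbers $\langle\omega_i,\beta^\vee\rangle$ occur among the exponents $u_{\xi,d}(M_d)$, and one of them is at least $2$ unless $\omega_i$ is minuscule. For the two middle nodes of $F_4$, an exponent $2$ is exhibited in the Appendix. This proves (a). By Lemma~\ref{top}, it also disproves Conjecture~\ref{c2} in types $D_\ell$ $(\ell\ge4)$, $E_\ell$ and $F_4$.

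In the remaining cases take $\lambda=2\omega_i$, where $i=\ell-1$ for $C_\ell$ $(\ell\ge3)$, and $i$ is the short node for $G_2$. We may assume that $m_+=Y_\xi Y_{\xi^+}$ with $\xi=(i,0)$. By Lemma~\ref{top}, a field as in Conjecture~\ref{c2} has highest monomial $Y_{\xi,d}Y_{\xi^+,d'}$. By (Q3), no $m_+A_\xi^{-k}$ with $k\ne0$ lies in $\MM$. So $d=d'$ by Lemma~\ref{forced}(a), and after a shift of $z$ we have $d=0$. Proposition~\ref{extremal} and the Appendix now show that the field is not elementary.
\end{proof}

\section{The case of $A_4$: a representation without a field}

The obstruction in Sect.~5 is a double pole, which a term with derivatives could cancel. We now give an obstruction that persists when derivatives and arbitrary coefficients are allowed.

\begin{thm}\label{counter}
Let $\g=A_4$ and $V=L(m_+)$, where
$$
m_+=Y_{(2,0)}\,Y_{(1,3)}\,Y_{(4,4)}\,Y_{(1,5)}\,Y_{(2,8)} .
$$
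There is no field in $\WW(\g)$ whose support contains a lift of $m_+$ and consists of lifts of monomials of $\chi_q(V)$.
\end{thm}

\begin{proof}
Consider the following five sequences of sites $\xi_1,\ldots,\xi_l$. In each of them $\xi_{s+1}\in N(\xi_s)$, the only member occurring in $m_+$ is $\xi_1$, and $\zeta=\xi_l^+$ occurs in $m_+$.
$$
\begin{array}{l|c}
\xi_1,\ldots,\xi_l&\zeta\\ \hline
(2,0),\ (1,1)&(1,3)\\
(1,3)&(1,5)\\
(1,5),\ (2,6)&(2,8)\\
(2,0),\ (3,1),\ (4,2)&(4,4)\\
(4,4),\ (3,5),\ (2,6)&(2,8)
\end{array}
$$
We claim that, for $k\ne0$, the monomial $m_+A_{\xi_1}^{-1}\cdots A_{\xi_{s-1}}^{-1}A_{\xi_s}^{-k}$ can lie in $\MM$ only if $k=1$ and $s<l$.

By (Q1), $k>0$. The representation $V$ is a subquotient of the tensor product of $V'=L(Y_{\xi_1}Y_\zeta)$ and three fundamental representations $L(Y_\eta)$. Every monomial of $L(Y_\eta)$ other than the highest one has $v_\eta>0$. Hence $Y_{\xi_1}Y_\zeta A_{\xi_1}^{-1}\cdots A_{\xi_{s-1}}^{-1}A_{\xi_s}^{-k}$ is a monomial of $V'$. Now $V'$ is a minimal affinization, so it is thin \cite{MY1}. Starting from its highest monomial, the moves at $\xi_1,\ldots,\xi_{l-1}$ are allowed in succession. The move at $\xi_l$ is then not allowed, since $u_\zeta=1$. The claim follows from Lemma~\ref{lattice}(c) and (M1).

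Suppose that a field as in the theorem exists. By Lemma~\ref{top}, its support contains a monomial $M=\prod Y_{\zeta,d(\zeta)}$, the product being over the five sites of $m_+$. Fix a row of the table and put $d=d(\xi_1)$. By the claim and Lemma~\ref{forced}(a) for the operators $S_j^-$, the support contains successively the monomials
$$
MA_{\xi_1,d}^{-1}A_{\xi_2,d+1}^{-1}\cdots A_{\xi_s,d+s-1}^{-1},\qquad 0\le s<l .
$$
The last of them contains $Y_{\xi_l,d+l-1}$. If $d(\zeta)\ne d+l-1$, then Lemma~\ref{forced}(a) applies once more and contradicts the claim. Thus $d(\zeta)=d(\xi_1)+l-1$ in every row.

The first three rows give $d(2,8)=d(2,0)+2$. The last two give $d(2,8)=d(2,0)+4$. This is a contradiction.
\end{proof}

\begin{rem}
Here the site $(2,8)$ imposes two independent conditions on the degrees. For a thin representation, the existence of the least element $m_\zeta$ reduces the conditions imposed by each site to the single equation \eqref{parent}.\qed
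\end{rem}

\section*{Appendix. The monomials $M_d$ in types $F_4$, $C_\ell$ and $G_2$}

We write $j_n$ for the variable at the site $(j,n)$. In $M_d$, the variables in the numerator have degree $d$, and those in the denominator have degree $d+1$. All formulas follow from \eqref{A} and \eqref{knit}.

\medskip
\noindent{\bf $F_4$ case.} The nodes $1,2$ are long. For $M_0=2_0$,
$$
M_1=\frac{1_2\,3_1\,3_3}{2_4},\qquad
M_2=\frac{2_2\,2_4\,4_2\,4_4}{1_6\,3_3\,3_5},\qquad
M_3=\frac{1_4\,3_3\,(3_5)^2\,3_7}{2_6\,2_8\,4_4\,4_6}.
$$
For $M_0=3_0$,
$$
M_1=\frac{2_1\,4_1}{3_2},\quad
M_2=\frac{1_3\,3_2\,3_4}{2_5\,4_3},\quad
M_3=\frac{2_3\,2_5\,4_5}{1_7\,3_4\,3_6},\quad
M_4=\frac{1_5\,(3_6)^2\,3_8}{2_7\,2_9\,4_7}.
$$

\medskip
\noindent{\bf $C_\ell$ case, $\ell\ge3$.} Put $i=\ell-1$ and $j=\ell-2$. For $M_0=i_0\,i_2$,
$$
M_1=\frac{j_1\,j_3\,\ell_1\,\ell_3}{i_2\,i_4},
$$
and the part of $M_2$ of color $i$ is $i_2\,(i_4)^2\,i_6$.

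\medskip
\noindent{\bf $G_2$ case.} The node $2$ is short. For $M_0=2_0\,2_2$,
$$
M_1=\frac{1_1\,1_3}{2_2\,2_4},\qquad M_2=\frac{2_4\,(2_6)^2\,2_8}{1_7\,1_9}.
$$

\end{document}
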